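\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb,fullpage,enumitem,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cy}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Proj}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\Nov}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\epsilon}

\begin{document}
\title{A Calabi--Yau threefold fibered by obstructed Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lagrangian fibration, bounding cochain, special Lagrangian, SYZ, family Floer cohomology, Tyurin degeneration}
\subjclass[2020]{53D37, 53D12 (Primary) 14J33, 53C38, 53D40 (Secondary)}

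\begin{abstract}
We construct a Lagrangian torus fibration of a simply connected projective Calabi--Yau threefold over the $3$-sphere, regular outside a finite graph, such that every fiber outside the graph has Maslov class zero, is homologically non-trivial, and is obstructed. Thus, the unobstructedness of fibers, on which the SYZ and family Floer constructions of mirrors depend, fails for Lagrangian fibrations in general.

The same deformation family contains Ricci-flat threefolds in which all but an arbitrarily small fraction of the volume is fibered by special Lagrangian tori, almost all of them obstructed. In both cases, the obstruction comes from lines on a Fano threefold in a Tyurin degeneration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $(X,\omega)$ be a symplectic manifold of dimension $2n$.

\begin{df}
A closed subset of $X$ is a \textbf{singular Lagrangian} if it is a finite union of isotropic submanifolds and the union of those of dimension $n$ is dense in it. A \textbf{Lagrangian fibration} is a proper continuous map from $X$ onto an $n$-manifold whose fibers are singular Lagrangians. It is \textbf{regular} over an open set if it restricts there to a smooth torus bundle.
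\end{df}

A singular Lagrangian is smooth and Lagrangian along a relatively open dense subset, so these are also Lagrangian fibrations in the sense of Solomon~\cite{So}. A spin Lagrangian submanifold is \textbf{obstructed} if its Fukaya $A_\infty$ algebra has no bounding cochain. See Section~\ref{sec:floer}. A smooth hypersurface of bidegree $(2,4)$ in $\Proj^1\times\Proj^3$ is a simply connected Calabi--Yau threefold.

\begin{tm}\label{tm:main}
Let $X\subset\Proj^1\times\Proj^3$ be a smooth hypersurface of bidegree $(2,4)$ with a K\"ahler form in the class $c_1(\cO(1,2))$. There is a Lagrangian fibration $f:X\to S^3$, regular outside a finite graph $\Delta$, such that for every $b\notin\Delta$ the torus $L_b=f^{-1}(b)$ has the following properties.
\begin{enumerate}
\item Its Maslov class vanishes, and its class in $H_3(X;\R)$ does not.
\item It is obstructed for every spin structure.
\item If $b$ is not on the equator of $S^3$, it remains obstructed when equipped with any rank one local system.
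\end{enumerate}
\end{tm}

\begin{cy}
For $b\notin\Delta$, the Fukaya $A_\infty$ algebra of $L_b$ is not quasi-isomorphic to an exterior algebra. Hence, by~\cite[Corollary 1.7]{So}, no anti-symplectic involution of $X$ preserves $L_b$ and acts on it by inversion.
\end{cy}

The obstruction persists for tori that are special Lagrangian in a Ricci-flat metric.

\begin{tm}\label{tm:slag}
For every $\delta>0$, there is a smooth hypersurface $X\subset\Proj^1\times\Proj^3$ of bidegree $(2,4)$ whose Ricci-flat metric in the class $c_1(\cO(1,2))$ has the following property. An open subset of volume at least $(1-\delta)\operatorname{vol}(X)$ is smoothly fibered by special Lagrangian tori, and almost every one of these tori is obstructed for every spin structure and every rank one local system.
\end{tm}

\subsection{Mirror symmetry}
Strominger, Yau and Zaslow~\cite{SYZ} propose to construct the mirror of a Calabi--Yau manifold as the moduli space of fibers of a torus fibration equipped with rank one local systems. In the family Floer program~\cite{Fu02,Ab}, such pairs must be objects of the Fukaya category, so the construction requires unobstructed fibers. Solomon~\cite{So} proves unobstructedness in the presence of a suitable anti-symplectic involution, and suggests in Example~1.9 that the argument should cover all reasonably well behaved fibrations. Yuan~\cite{Yu} records the unobstructedness of SYZ fibers as a folklore speculation.

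Theorem~\ref{tm:main} shows that unobstructedness does not follow from the usual global properties: a projective simply connected total space, a spherical base, a discriminant of codimension two, and graded, homologically essential fibers. In the example, every pair that defines an object lies over a $2$-sphere in the base, so the regular fibers produce no three-dimensional mirror. Theorem~\ref{tm:slag} shows that unobstructedness does not follow from the conclusion of the metric SYZ conjecture~\cite[Conjecture 1.1]{Li26} either.

The mechanism is as follows. Degenerate $X$ to a union of two Fano threefolds meeting along a K3 surface $S$. Our tori are circle bundles over Lagrangian tori $F\subset S$. The lines in either Fano threefold meet $S$ along a curve $E$, and each point of $F\cap E$ gives a holomorphic disk bounded by a circle fiber. Since the class of $E$ is not proportional to the K\"ahler class, $F\cdot E$ need not vanish.

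This degeneration is not maximal, and our results do not concern the tori that collapse at a large complex structure limit. The fibers of $f$ over the two poles are skeleta of affine threefolds. We do not claim that $f$ is special Lagrangian, or tame in the sense of~\cite[Appendix A]{So}, or that the fibration of Theorem~\ref{tm:slag} extends to all of $X$.

\subsection{Context}
The theorem of~\cite{So} applies to the fibrations studied in~\cite{CM,CMS}. Shelukhin, Tonkonog and Vianna~\cite{STV} show that the least area of a disk contributing to the Maurer--Cartan equation is a concave function on the base. An early version of their paper deduces unobstructedness from an additional hypothesis on the fibration. In our example the least area is $1-|\lambda|$, where $\lambda\in[-1,1]$ is the height on $S^3$, and it tends to zero at just two points. Auroux~\cite{Au23} found a failure of the family Floer picture for a log Calabi--Yau fourfold. It is caused by disks of negative Maslov index, which do not occur here.

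Several ingredients are known. Circle bundles over Lagrangians in a divisor are due to Biran~\cite{Bi}. Fibrations of conic bundles are constructed by reduction in~\cite{AAK}. The use of a skeleton as a singular fiber is due to Evans and Mauri~\cite{EM}. Mirror symmetry for degenerations into two pieces is studied in~\cite{Au08,DHT}. The local model for our disks is a version of the disk of Aganagic and Vafa~\cite{AV}. Theorem~\ref{tm:slag} uses the metric asymptotics of Li and Tosatti~\cite{LT}, which follow~\cite{SZ,Li23}, and Yuan's continuation theorem~\cite{Yu}. Theorem~\ref{tm:main} uses neither, and all disks counted in its proof are regular.

\subsection{Outline}
Section~\ref{sec:floer} gives two criteria for obstructedness. Section~\ref{sec:conic} describes the reduced spaces of a conic bundle over a K3 surface. Section~\ref{sec:deg} identifies $X$, minus two skeleta, with such a conic bundle. Section~\ref{sec:disks} finds the disks of least area and their signs. Section~\ref{sec:fib} constructs the fibration and ends with the proof of Theorem~\ref{tm:main}. Section~\ref{sec:slag} proves Theorem~\ref{tm:slag}. Appendices~\ref{sec:generic} and~\ref{sec:skel} contain lemmas on generic tori and on skeleta.

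\section{Floer theoretic preliminaries}\label{sec:floer}
We use the de Rham model of the Fukaya $A_\infty$ algebra~\cite{FOOO,Fu10}, with the conventions of~\cite[Section 4]{So}. Let $L$ be a closed oriented spin Lagrangian of Maslov class zero in a closed symplectic $6$-manifold $X$. Write $\Nov$ for the Novikov field with parameter $T$ and $\Nov_+$ for its elements of positive valuation. A \textbf{bounding cochain} is a $1$-form $b$ with coefficients in $\Nov_+$ such that
\begin{equation}\label{eq:mc}
\sum_{k,\beta}T^{\omega(\beta)}\m_{k,\beta}(b,\ldots,b)=0 .
\end{equation}
A rank one local system is a homomorphism from $H_1(L)$ to the elements of $\Nov$ of valuation zero. It multiplies each term of~\eqref{eq:mc} by its value on $\partial\beta$. Solvability of~\eqref{eq:mc} is independent of the tame almost complex structure $J$ and invariant under symplectomorphisms.

\begin{lm}\label{lm:crit}
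Suppose the non-constant stable $J$-holomorphic disks on $L$ of area at most $a$ are finitely many regular embedded disks $w_i$ of area $a$, with signs $\varepsilon_i$. If
\[
o=\sum_i\varepsilon_i[\partial w_i]\neq0\in H_1(L;\R),
\]
then $L$ is obstructed. If moreover the classes $[\partial w_i]$ are all equal, then $L$ is obstructed for every rank one local system.
\end{lm}

\begin{proof}
The terms of~\eqref{eq:mc} with $\beta=0$ sum to $db\pm b\wedge b=db$. The terms with $\beta\neq0$ and $k>0$ have valuation greater than $a$. The moduli space of disks of area $a$ with one boundary marked point is regular and consists of the circles $\partial w_i$. So, the coefficient of $T^a$ in~\eqref{eq:mc} is a closed form Poincar\'e dual to $\pm o$. Under the last hypothesis, a local system multiplies this class by a non-zero number.
\end{proof}

Passing to a minimal model gives classes $\m_{0,\beta}\in H^2(L)$ and a series
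\[
Q_L=\sum_\beta T^{\omega(\beta)}Y^{\partial\beta}\m_{0,\beta}.
\]
By the divisor axiom~\cite{Fu10}, the Maurer--Cartan equation for $b\in H^1(L;\Nov_+)$ and a local system $y$ reads $Q_L(ye^b)=0$.

\begin{tm}[{Yuan~\cite[Theorem 1.1]{Yu}}]\label{tm:yuan}
The condition that $Q_L$ vanish identically is independent of choices and is preserved by Lagrangian isotopy.
\end{tm}

Call two pairs $(X,L)$ \textbf{deformation equivalent} if they are joined by a smooth family of pairs in which $[\omega]\in H^2(X;\R)$ is constant.

\begin{lm}\label{lm:ae}
Suppose an open subset of $X$ is a Lagrangian torus bundle over a ball, and one fiber is deformation equivalent to an obstructed torus. Then almost every fiber is obstructed for every rank one local system.
\end{lm}

\begin{proof}
By Moser's theorem and Theorem~\ref{tm:yuan}, every fiber has $Q\neq0$. The area $\omega(\beta)$ is an affine function of the action coordinates with linear part $\partial\beta$. Hence, outside countably many planes, $\omega(\beta)=\omega(\beta')$ implies $\partial\beta=\partial\beta'$. For such a fiber, the coefficient of the lowest power of $T$ in $Q$ is a single monomial in $Y$. So, $Q(ye^b)\neq0$ for all $y$ and $b$.
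\end{proof}

\section{Conic bundles over K3 surfaces}\label{sec:conic}
\subsection{Definition}
Throughout, $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\begin{df}
A \textbf{conic datum} is a triple $(S,\cL,\sigma)$ where
\begin{itemize}
\item $S$ is a K3 surface, with holomorphic volume form $\Omega_S$.
\item $\cL$ is a Hermitian holomorphic line bundle whose Chern form $\omega_S$ is positive.
\item $\sigma\in H^0(\cL^2)$ defines a reduced curve $C$ with at worst nodes.
\end{itemize}
\end{df}

The associated \textbf{conic bundle} is $Z=\{(u,v)\in\cL\oplus\cL\,|\,uv=\sigma\}$, with projection $\pi:Z\to S$. It is smooth except for an ordinary double point over each node of $C$. Set
\[
N=1+\|u\|^2+\|v\|^2,\qquad \omega=\pi^*\omega_S+dd^c\log N,\qquad \mu=\frac{\|u\|^2-\|v\|^2}{N}.
\]
Locally, $\omega=dd^c\log(e^\varphi+|u|^2+|v|^2)$ with $\varphi$ strictly plurisubharmonic, so $\omega$ is K\"ahler. The circle action $(e^{i\vartheta}u,e^{-i\vartheta}v)$ has the proper moment map $\mu:Z\to(-1,1)$. Its fixed locus is $\mu^{-1}(0)\cap\pi^{-1}(C)$. The set $\{u\neq0\}$ is the complement of the zero section in $\cL$, so $H^1(Z;\R)=0$ when $Z$ is smooth.

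The map $\pi$ identifies $\mu^{-1}(\lambda)/S^1$ with $S$. The reduced form $\omega_\lambda$ is K\"ahler on $S$ if $\lambda\neq0$, and on $S\setminus C$ if $\lambda=0$. Over $S\setminus C$, the form $\theta=-d^c\log\|\sigma\|$ is a primitive of $\omega_S$, and
\[
\pi^*\theta+d^c\log N=N^{-1}\pi^*\theta+\mu\,d^c\log|u/v| .
\]
Since $d^c\log|u/v|$ is closed, we obtain
\begin{equation}\label{eq:red}
\omega_\lambda=d(N^{-1}\theta),
\end{equation}
where $N$ is evaluated on $\mu^{-1}(\lambda)$.

A circle invariant Lagrangian torus that misses the fixed locus has the form
\[
L(\lambda,F)=\mu^{-1}(\lambda)\cap\pi^{-1}(F)
\]
for an $\omega_\lambda$-Lagrangian torus $F$. Hamiltonian isotopies of $F$ lift to Hamiltonian isotopies of $L(\lambda,F)$.

\begin{df}
The torus $L(\lambda,F)$ is \textbf{admissible} if $F$ has Maslov class zero, and either $F\cap C=\emptyset$ or $|\lambda|>1/2$.
\end{df}

\subsection{Straightening the reduced spaces}
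\begin{pr}\label{pr:q}
There is a continuous circle invariant map $q:Z\to S$ with the following properties. Write $q_\lambda:S\to S$ for the map it induces at level $\lambda$.
\begin{enumerate}
\item\label{it:qpm} There are smooth invariant maps $q^+$ on $\{u\neq0\}$ and $q^-$ on $\{v\neq0\}$ such that $(1\mp\lambda)(q^\pm_\lambda)^*\omega_S=\omega_\lambda$. Away from the fixed locus, $q=q^\pm$ where $\pm\mu\geq0$.
\item\label{it:qdiff} Each $q_\lambda$ is a homeomorphism that fixes $C$ pointwise and is homotopic to the identity. It is a diffeomorphism of $S$ if $\lambda\neq0$, and of $S\setminus C$ if $\lambda=0$.
\end{enumerate}
\end{pr}

\begin{proof}
Let $h=\|\sigma\|^2$. The Liouville field of $\theta$ is $-\xi/h$, where $\xi$ is a positive constant multiple of the gradient of $h$. Since $\sigma$ is holomorphic, $\xi h=\kappa h$, where $\kappa$ is a positive constant multiple of $\|\nabla\sigma\|^2$. Let $\psi^s$ be the flow of $\xi$. For $p\in Z$ with $u\neq0$ and $x=\pi(p)$, define $s(p)$ by
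\[
\int_0^{s(p)}\exp\Big(\int_0^s\kappa(\psi^{s'}x)\,ds'\Big)ds=\frac{\log(1+2h(x)/\|u\|^2)}{h(x)},
\]
and put $q^+(p)=\psi^{s(p)}(x)$. The right side extends smoothly across $h=0$, and the integrand is at least $1$. So, $q^+$ is well defined and smooth.

If $x\in C$, then $q^+(p)=x$. Otherwise, the integrand equals $h(\psi^sx)/h(x)$. Hence $q^+(p)$ is obtained from $x$ by following the Liouville flow backwards for time $t(p)=\log(1+2\|v\|^2)$. As $\theta$ vanishes on the Liouville field, $(q^+)^*\theta=e^{-t}\pi^*\theta$. Since $1-\mu=e^t/N$, equation~\eqref{eq:red} gives the identity in~\ref{it:qpm}. Define $q^-$ by exchanging $u$ and $v$. The two maps agree where $\mu=0$. Define $q$ by~\ref{it:qpm}, and let $q=\pi$ on the fixed locus.

We check continuity at the fixed locus. As $p$ approaches it, $t(p)$ and $h(x)$ tend to zero. Along the backward Liouville flow, $dh/dt=\kappa$ is bounded, so $h(q(p))\to0$. Since $C$ is nodal, $\|\nabla\sigma\|\geq c\|\sigma\|^{1/2}$ near $C$ for some $c>0$. The gradient line from $x$ to $q(p)$ therefore has length $O(h(q(p))^{1/4})$, which tends to zero.

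Scaling $t$ to zero gives a homotopy from $q_\lambda$ to the identity. The map $q_\lambda$ preserves $S\setminus C$, and by~\ref{it:qpm} it is an orientation preserving local diffeomorphism wherever $\omega_\lambda$ is defined. Thus, it is a covering of degree one of $S$, or of $S\setminus C$. This proves~\ref{it:qdiff}.
\end{proof}

\section{The degeneration}\label{sec:deg}
\subsection{Definition}\label{ssec:degdef}
Embed $M=\Proj^1\times\Proj^3$ in $\Proj^{19}$ by $\cO(1,2)$, and let $\widehat M$ be its affine cone. Let $H_1,H_2$ be the hyperplane classes of the two factors, and let $\ell=H_1+2H_2$. Choose general coordinates $[u:v:z]$ on $\Proj^{19}$ with $z\in\C^{18}$. Then $M$ misses the line $\{z=0\}$, and
\[
Y_+=M\cap\{v=0\},\qquad Y_-=M\cap\{u=0\}
\]
are smooth Fano threefolds that meet transversally in a K3 surface $S\subset\Proj^{17}$. On $S$, we have $\ell\cdot H_1=8$, $\ell\cdot H_2=12$ and $\ell^2=32$. By the Lefschetz theorem, $H_1,H_2$ span a primitive rank two sublattice of $H^2(S;\Z)$.

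The lines in $M$ are the curves $\Proj^1\times\{y\}$. Write $v=x_0Q_0(y)+x_1Q_1(y)$ with $Q_0,Q_1$ quadrics. The lines in $Y_+$ are parametrized by the smooth curve $Q_0=Q_1=0$, and they sweep out a divisor of class $2H_2-H_1$ in $Y_+$. Four general quadrics in $\Proj^3$ have no common zero, so $S$ contains no line. Thus, each line in $Y_+$ meets $S$ in one point, and these points form a smooth curve $E_+$. Define $E_-$ similarly. For an oriented surface $F\subset S$ with $F\cdot\ell=0$, we have
\begin{equation}\label{eq:k}
F\cdot E_+=F\cdot E_-=4\,F\cdot H_2 .
\end{equation}

Let $\sigma(z)$ be a general quadric. It cuts out a smooth curve $C\subset S$ meeting $E_\pm$ in finitely many points. Define
\[
X_\e=\{[u:v:z]\,|\,uv=\sigma(z),\ (\e u,\e v,z)\in\widehat M\},
\]
and equip it with the Fubini--Study form $\omega$, in which a line has area $1$. For $\e\neq0$, the map $[u:v:z]\mapsto[\e u:\e v:z]$ identifies $X_\e$ with
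\begin{equation}\label{eq:hyp}
\{uv=\e^2\sigma\}\subset M .
\end{equation}
This is a hypersurface of bidegree $(2,4)$, smooth for small $\e\neq0$, and $[\omega]=\ell$. The limit $X_0$ consists of the conic bundle $Z$ of $(S,\cO(1),\sigma)$, with the form of Section~\ref{sec:conic}, and the points $p_+=[1:0:0]$ and $p_-=[0:1:0]$. Since $\widehat M$ is transverse to $\{u=v=0\}$ away from the origin, the family $X_\e$ is smooth along $Z$.

\subsection{Embedding the conic bundle}
\begin{pr}\label{pr:emb}
There are $\e_0>0$ and a smooth family of symplectic embeddings $\iota_\e:Z\to X_\e$, $0\leq\e\leq\e_0$, starting at the inclusion, with the following property. The complement of $\iota_{\e_0}(Z)$ is a disjoint union of singular Lagrangians $K_+$ and $K_-$, and $\mu\circ\iota_{\e_0}^{-1}$ tends to $\pm1$ at $K_\pm$.
\end{pr}

\begin{proof}
In the chart $u=1$, let $\phi=\log(1+|v|^2+|z|^2)$, so $\omega=dd^c\phi$. The function $\phi$ has no critical point on $Z$, because it increases along the flow $(e^{2s}v,e^sz)$. Also, $|\nabla\phi|^2=O(\phi)$. Hence the backward Liouville flow of $d^c\phi$ on $Z$ exists for all time and converges to $p_+$.

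Fix a small $c>0$. For $\e_0$ small, $\phi|_{X_\e}$ has no critical value in $[c,5c]$. By Gray's theorem, the level sets $\Sigma_\e=X_\e\cap\{\phi=3c\}$ are identified by a smooth family of contactomorphisms. Lifting these to the symplectizations gives symplectic embeddings
\[
j_\e:Z\cap\{\phi<4c\}\to X_\e,
\]
smooth in $\e\geq0$. The image of $j_\e$ is a neighborhood of the skeleton of $X_\e\cap\{\phi\leq c\}$ with the skeleton removed. Before making this construction, we may add to the Liouville form a family of exact forms, supported in $\{\phi<c\}$ and vanishing for $\e$ near $0$. This does not affect $j_\e$ near $\Sigma_0$. By Lemma~\ref{lm:skel}, we can thus arrange that the skeleton $K_+$ at $\e=\e_0$ is a singular Lagrangian. Do the same at $p_-$.

On the compact part of $Z$ outside the two sets $\{\phi<c\}$, symplectic parallel transport gives embeddings $k_\e$. On a collar of $\Sigma_0$, the isotopy $k_\e^{-1}j_\e$ is Hamiltonian because $H^1(\Sigma_0;\R)=0$. For $\e_0$ small, cutting off its Hamiltonian interpolates between $j_\e$ and $k_\e$ within the collar. The result is $\iota_\e$.
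\end{proof}

Let $L\subset Z$ be a closed Lagrangian. Since $H^1(Z;\R)=0$, every isotopy of symplectic embeddings of $Z$ is Hamiltonian. So, the pairs $(X_\e,\iota_\e(L))$ with $\e>0$ are all symplectomorphic. Moreover, every real $1$-cycle in $L$ bounds in $Z$, so the periods of $\omega$ on $H_2(\Proj^{19},\iota_\e(L))$ are independent of $\e\geq0$.

\section{Holomorphic disks}\label{sec:disks}
This section proves the following theorem.

\begin{tm}\label{tm:obs}
Let $L=L(\lambda,F)\subset Z$ be admissible with $F\cdot H_2\neq0$, and let $0<\e\leq\e_0$. Then $\iota_\e(L)\subset X_\e$ has Maslov class zero and non-zero real homology class, and it is obstructed for every spin structure. If $\lambda\neq0$, it is obstructed for every rank one local system.
\end{tm}

By the last paragraph of Section~\ref{sec:deg}, we may take $\e$ as small as we like. By symmetry, we assume $\lambda\geq0$. Put $a=1-\lambda$.

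\subsection{Disks in the limit}
On $Z\cap\{u\neq0\}$, consider
\[
\Phi=\log(|u|^2+|v|^2+|z|^2)-\lambda\log|u|^2-a\log|z|^2 .
\]
The restriction of $\Phi$ to a fiber of $\pi$ is critical along $\mu^{-1}(\lambda)$. Let $G$ be the critical value, a function on $S$. Then
\begin{equation}\label{eq:dPhi}
d(\Phi-\pi^*G)=0\quad\text{at points of }\mu^{-1}(\lambda),
\end{equation}
and therefore $\omega_\lambda=a\,\omega_S+dd^cG$. When $\lambda=0$, we have $G=\log(1+2\|\sigma\|)$ and $F\cap C=\emptyset$. In that case, replace $G$ by its regularized maximum with a small positive constant, which does not change it near $F$. In all cases,
\[
\bar\omega=a\,\omega_S+dd^cG
\]
is a K\"ahler form on $S$ equal to $\omega_\lambda$ near $F$. In particular, $F\cdot\ell=0$.

Since $S$ contains no line, its curves have $\bar\omega$-area greater than $a$. By Lemma~\ref{lm:generic}, after a small Hamiltonian isotopy of $F$ we may assume the following.
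\begin{itemize}
\item $F$ is transverse to $E_\pm$ and misses $E_\pm\cap C$.
\item $F$ bounds no non-constant holomorphic disk in $S$ of $\bar\omega$-area at most $a$.
\end{itemize}

\begin{lm}\label{lm:limit}
Up to reparametrization, a non-constant stable holomorphic disk in $X_0$ with boundary on $L$ and area at most $a$ has the form
\begin{equation}\label{eq:w0}
\tau\mapsto[1:\tau^2\sigma(\xi):\tau\xi],\qquad \tau\in D^2,\quad[\xi]\in F,
\end{equation}
or, if $\lambda=0$, the same form with $u$ and $v$ exchanged. Its area is $a$.
\end{lm}

\begin{proof}
A sphere component must be a line, and then $\lambda=0$ and the line meets $L$. A line in $X_0$ projects to a point of $S$. But for $\lambda=0$ the conics over $F$ are smooth. So, there are no sphere components.

Let $w=[u:v:z]$ be a non-constant disk component, where $u,v,z$ are holomorphic with no common zero. Let $n_u,n_z$ be the numbers of zeros of $u$ and $z$. The map $[z]$ extends to a holomorphic disk $\bar w$ in $S$ with boundary on $F$. Equation~\eqref{eq:dPhi} and the Poincar\'e--Lelong formula give
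\[
\int w^*\omega=\int\bar w^*\bar\omega+\lambda n_u+an_z .
\]
So, $\bar w$ has area at most $a$ and is a constant $x\in F$.

If $x\notin C$, then $w$ lies in the smooth conic over $x$. The torus $L$ divides this conic into a disk of area $1-\lambda$ containing $p_+$ and a disk of area $1+\lambda$ containing $p_-$. If $x\in C$, then $\lambda>1/2$ and $w$ lies in the line over $x$ through $p_+$. This line is divided into a disk of area $1-\lambda$ containing $p_+$ and a disk of area $\lambda>a$. The area of $w$ is a non-negative integer combination of the two areas, and the lemma follows.
\end{proof}

\subsection{Disks near a line}
Let $x\in F\cap E_+$, and let $\Proj^1\times\{y\}$ be the line in $Y_+$ through $x$. Trivialize $\cO(2)$ over a small neighborhood $V\subset\Proj^3$ of $y$. After a linear change of the coordinates $x_0,x_1$ of $\Proj^1$, depending holomorphically on the point of $V$, we have on $\Proj^1\times V$
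\[
u=x_0,\qquad v=q_0x_0+q_1x_1,\qquad \sigma=Ax_0^2+Bx_0x_1+x_1^2 .
\]
Here $q_0,q_1,A,B$ are functions on $V$, and we have used $x\notin C$. Complete $q_0,q_1$ to coordinates $(\zeta,q_0,q_1)$ centered at $y$. For $\e$ small, the functions
\[
\zeta,\qquad\eta=q_0-\e^2A,\qquad\eta'=q_1-\e^2B
\]
are again coordinates on $V$. The hypersurface~\eqref{eq:hyp} becomes $\eta x_0^2+\eta'x_0x_1=\e^2x_1^2$, so $x_0\neq0$ on it. Put
\[
s=\e x_1/x_0,\qquad r=s-\eta'/\e .
\]
The equation is now $\eta=sr$. Thus, $(\zeta,s,r)$ identifies the part of $X_\e$ over $V$ with an open subset of $\C^3$.

Near the circle $\gamma_x=L\cap\pi^{-1}(x)$, the functions $\zeta,\eta,s$ extend holomorphically to $\e=0$. There, $(\zeta,\eta)$ are coordinates on $S$ in which $E_+=\{\eta=0\}$, and $s$ is a fiber coordinate proportional to $1/u$. So, near $\gamma_x$, the torus $L$ is given by
\begin{equation}\label{eq:Lloc}
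(\zeta,\eta)\in F,\qquad|s|=\rho(\zeta,\eta),
\end{equation}
for a positive function $\rho$. If $\lambda=0$, make the same construction for $x\in F\cap E_-$, exchanging $u$ and $v$. Let $I$ be $F\cap E_+$ if $\lambda>0$, and $F\cap(E_+\cup E_-)$ if $\lambda=0$.

Choose tori $L'_\e\subset X_\e$ converging smoothly to $L$ that are given by~\eqref{eq:Lloc} near $\gamma_x$ for each $x\in I$. Following Fukaya~\cite{Fu10}, choose diffeomorphisms of $X_\e$, supported near $L$ and converging smoothly to the identity, that carry $L'_\e$ to $\iota_\e(L)$. They carry the complex structure of $X_\e$ to a tame almost complex structure $J$. We identify $J$-holomorphic disks on $\iota_\e(L)$ with holomorphic disks on $L'_\e$, and we measure areas on $\iota_\e(L)$.

For $x\in I$, let $\rho_0=\rho(0,0)$, and define an embedded disk on $L'_\e$ by
\[
w_x(\tau)=(\zeta,s,r)=(0,\rho_0\tau,0).
\]
As $\e\to0$, it converges in $\Proj^{19}$ to a disk of Lemma~\ref{lm:limit}. The periods are independent of $\e$, so its area is $a$.

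\begin{lm}\label{lm:all}
For $\e$ small, the disks $w_x$, $x\in I$, are the only non-constant stable holomorphic disks on $L'_\e$ of area at most $a$.
\end{lm}

\begin{proof}
Let $w_\e$ be a sequence of such stable disks with $\e\to0$. It suffices to show that a subsequence consists of disks $w_x$. The torus $L$ is isotropic in $\Proj^{19}$ with trivial symplectic normal bundle, so it lies in an open Lagrangian submanifold, and Gromov compactness applies. By Lemma~\ref{lm:limit}, a subsequence converges to a limit with one component. Up to exchanging $u$ and $v$, the limit is~\eqref{eq:w0}. So, $w_\e=[1:v_\e:z_\e]$ is a smooth disk, with $v_\e\to\tau^2\sigma(\xi)$ and $z_\e\to\tau\xi$ uniformly. By Hurwitz's theorem, we may reparametrize so that $z_\e(0)\perp\xi$.

Consider $W_\e=(\e,\e v_\e,z_\e):D^2\to\widehat M$. Let $d_\e=|W_\e(0)|$, so $\e\leq d_\e\to0$. Pass to a subsequence for which $W_\e(0)/d_\e$ converges to a unit vector $\Xi'$. Then $\Xi'$ is orthogonal to $\Xi=(0,0,\xi)$, and its $v$ coordinate vanishes since $v_\e(0)\to0$. The maximum principle applied to $(W_\e(\tau)-W_\e(0))/\tau-\Xi$ gives
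\begin{equation}\label{eq:line}
W_\e(\tau)=d_\e\Xi'+\tau\Xi+o(d_\e+|\tau|),
\end{equation}
uniformly on $D^2$. In particular, $W_\e(d_\e\tau)/d_\e\to\Xi'+\tau\Xi$ for all $\tau\in\C$. Hence $\Xi,\Xi'$ span a line in $Y_+$ through $x=[\xi]$, so $x\in F\cap E_+$. By~\eqref{eq:line}, the image of $w_\e$ in $M$ converges uniformly to this line.

We may therefore write $w_\e$ in the coordinates $(\zeta,s,r)$. Its boundary converges to $\gamma_x$ and satisfies~\eqref{eq:Lloc}. The map $(\zeta,\eta)\circ w_\e$ is a holomorphic disk with boundary on $F$ in a small neighborhood of $x$, so it is constant by Stokes' theorem. The function $s\circ w_\e$ then has constant modulus and winding number one on the boundary. So, it is a multiple of an automorphism of the disk, and it has a zero. Thus the constant $\eta=sr$ is zero, and $r\equiv0$. Finally, $(\zeta,0)\in F\cap E_+$ forces $\zeta=0$.
\end{proof}

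\subsection{Signs}
Fix an orientation and a spin structure on $L$.

\begin{lm}\label{lm:sign}
The disks $w_x$ are regular. Orient $T_xF$ so that the direction of $\partial w_x$, followed by $T_xF$, gives the orientation of $L$. Then the sign of $w_x$ is $\varepsilon$ times the local intersection number of $F$ and $E_\pm$ at $x$, where $\varepsilon=\pm1$ is independent of $x$.
\end{lm}

\begin{proof}
Let $P=T_xF\subset\C^2$. The linearized operator at $w_x$ is $\bar\partial$, acting on maps $(\dot\zeta,\dot s,\dot r):D^2\to\C^3$ with boundary conditions
\[
(\dot\zeta,\rho_0\tau\dot r)\in P,\qquad\operatorname{Re}(\dot s/\tau)=d\rho(\dot\zeta,\rho_0\tau\dot r).
\]
The maps with $\dot\zeta=\dot r=0$ form a surjective subproblem whose kernel consists of the infinitesimal automorphisms of the disk. The quotient operator $D_P$ acts on $(\dot\zeta,\dot r)$. Its boundary condition has Maslov index $-2$, so its index is zero.

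Let $\chi$ be a function equal to $0$ near the origin and to $1$ near $\partial D^2$, and let $\nu=(0,\bar\partial\chi/(\rho_0\tau))$. If $D_P(\dot\zeta,\dot r)=c\nu$, then $(\dot\zeta,\rho_0\tau\dot r+c(1-\chi))$ is holomorphic with boundary values in $P$. So, it is constant, and its second component is $c$. This identifies the restriction
\[
D_P:D_P^{-1}(\C\nu)\to\C\nu\qquad\text{with}\qquad d\eta:P\to\C .
\]
By counting dimensions, $\C\nu$ surjects onto the cokernel of $D_P$. Hence $\det D_P\cong\det P\otimes(\det\C)^*$, and $D_P$ is invertible exactly when $d\eta|_P$ is. This proves regularity.

This description is valid, and continuous, for every totally real plane $P$ with a frame, every $\rho_0>0$, and every linear form $d\rho$. These data form the connected space $GL_2(\C)\times\R_{>0}\times\R^2$. The boundary direction and the frame of $P$ give a framing of the boundary condition. The canonical orientation of the determinant line is continuous in families and invariant under isomorphisms~\cite[Proposition 3.2]{So}. So, it differs from the orientation of $\det P\otimes(\det\C)^*$ by a sign $\varepsilon$ that depends only on whether this framing lifts to the spin structure. Along $\gamma_x$, the framing is a circle invariant oriented framing of $TL$. Any two such framings along orbits are homotopic, so $\varepsilon$ is independent of $x$. Finally, the sign of $d\eta|_P$ is the local intersection number.
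\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:obs}]
Let $\gamma\in H_1(L)$ be the boundary class of the disks~\eqref{eq:w0}, and orient $F$ accordingly. By~\eqref{eq:k}, the number $k=F\cdot E_\pm$ is non-zero. By Lemma~\ref{lm:sign}, the disks from $E_+$ contribute $\varepsilon k\gamma$ to the class $o$ of Lemma~\ref{lm:crit}. If $\lambda=0$, the disks from $E_-$ have boundary $-\gamma$ and induce the opposite orientation of $F$. So, they contribute $\varepsilon(-k)(-\gamma)$. By Lemma~\ref{lm:all},
\[
o=\begin{cases}\varepsilon k\gamma,&\lambda>0,\\2\varepsilon k\gamma,&\lambda=0.\end{cases}
\]
Lemma~\ref{lm:crit} gives both obstructedness claims.

The Poincar\'e residue gives holomorphic volume forms on $X_\e$ that converge on $Z$ to $\frac{du}{u}\wedge\pi^*\Omega_S$. On $L$, this form restricts to $i\,d\vartheta\wedge\pi^*\Omega_S$. Its phase lifts to $\R$ because that of $\Omega_S|_F$ does. So, $\iota_\e(L)$ has Maslov class zero. The class $[F]$ is non-zero, has square zero, and is orthogonal to $\ell$. By the Hodge index theorem, it is not of type $(1,1)$, so $\int_F\Omega_S\neq0$. Hence the period of $\iota_\e(L)$ is non-zero for small $\e$.
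\end{proof}

\section{The fibration}\label{sec:fib}
We first construct a fibration on a conic bundle whose curve lies over a graph. We then transport it to $Z$. The following standard fact is used twice.

\begin{lm}\label{lm:iso}
In a symplectic $4$-manifold, an isotopy of closed symplectic surfaces, possibly with nodes near which it is stationary, is induced by a compactly supported Hamiltonian isotopy.
\end{lm}

\begin{proof}
Take the velocity $\nu$ to be symplectically orthogonal to the surface. Then $\omega(\nu,\cdot)$ annihilates the tangent bundle of the surface. So, along the surface, it is the differential of a compactly supported function that vanishes on the surface and near the nodes. Use this function as the Hamiltonian.
\end{proof}

\subsection{Smoothing a Kummer surface}
\begin{pr}\label{pr:k3}
There are a conic datum $(S',\cL',\sigma')$, with curve $C'$, and a Lagrangian fibration $g:S'\to S^2$, regular outside four points, with the following properties.
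\begin{enumerate}
\item $c_1(\cL')$ is primitive of square $32$.
\item $g(C')$ lies in a finite graph, and each fiber meets $C'$ in a finite union of arcs and points.
\item\label{it:disp} Each regular fiber has Maslov class zero and non-zero homology class, and is Hamiltonian isotopic to a torus disjoint from $C'$.
\end{enumerate}
\end{pr}

\begin{proof}
Let $A=\C/\Z[i]$, the double cover of $\Proj^1$ branched at the zeros of a quartic $P$. For a general form $R$ of bidegree $(4,4)$, consider the double covers of $\Proj^1\times\Proj^1$ given by
\[
S_\tau=\{w^2=P(x)P(y)+\tau R(x,y)\}.
\]
Then $S_0=(A\times A)/\pm1$, and $S_\tau$ is a K3 surface for small $\tau\neq0$. The total space is smooth, and $\tau$ has a non-degenerate critical point at each of the sixteen singular points of $S_0$.

Let $\cL'$ be the pull-back of $\cO(1,8)$. Its square is $32$, and modulo $2$ it is the class of a smooth elliptic curve, which is primitive. So, $\cL'$ is primitive. Let $\sigma'=\sigma_1(x)\sigma_2(y)$, where $\sigma_1,\sigma_2$ have degrees $2,16$ and have simple zeros distinct from those of $P$. The curves $C_\tau=\{\sigma'=0\}\subset S_\tau$ are nodal and stay away from the singular points of $S_0$. Near their nodes, $(x,y,\tau)$ are coordinates on the total space.

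Give $A\times A$ the flat product form in the class $c_1(\cL')$. Taking real parts defines a Lagrangian fibration
\[
S_0\to(\R^2/\Z^2)/\pm1=S^2,
\]
regular outside four points. Its fibers are images of products of circles. The curve $C_0$ is the image of finitely many curves $\{c\}\times A$ and $A\times\{c\}$. So, $C_0$ maps to a graph and meets each fiber in the images of finitely many circles. The form $dz_1\wedge dz_2$ has constant phase on the fibers. A given fiber is moved off $C_0$ by a Hamiltonian $h_1(z_1)+h_2(z_2)$, where $h_j$ is even and supported near the zeros of $\sigma_j$. This Hamiltonian vanishes near the singular points.

Near a singular point, in unitary coordinates, the flat form has potential $\varrho=|z_1|^2+|z_2|^2$. Replace it by $\chi(\varrho)$, where $\varrho\chi'(\varrho)$ has positive derivative for $\varrho>0$, equals $\varrho^2$ near zero, and equals $\varrho$ outside a small interval. The radial map $z\mapsto\sqrt{\chi'(\varrho)}\,z$ identifies the new form with the flat one. Now $\varrho^2$ is the squared norm in the local embedding $(z_1^2,\sqrt2z_1z_2,z_2^2)$ of $S_0$ into $\C^3$. So, the resulting metric on $\cL'$ extends smoothly to the total space, with positive curvature at the singular points. Take the extension independent of $\tau$ near the nodes of $C_0$. After multiplying it by $e^{-K|\tau|^2}$ with $K$ large, its curvature is K\"ahler near $S_0$.

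For small $\tau>0$, parallel transport gives a continuous map $S_\tau\to S_0$ that collapses sixteen Lagrangian spheres and is a symplectomorphism elsewhere~\cite[Section 1]{Se}. The images of the curves $C_\tau$ form an isotopy that is stationary near the nodes. By Lemma~\ref{lm:iso}, we may correct the map so that it carries $C_\tau$ to $C_0$. Let $S'=S_\tau$, and let $g$ be the pull-back of the fibration of $S_0$. The holomorphic volume forms of $S_\tau$ converge to $dz_1\wedge dz_2$, which gives the first two claims of~\ref{it:disp}. The remaining claims are inherited from $S_0$.
\end{proof}

\subsection{Lifting to the conic bundle}
Let $Z'$ be the conic bundle of $(S',\cL',\sigma')$. Let $\Gamma_0\subset S^2$ consist of the four points of Proposition~\ref{pr:k3}, and let $\Gamma$ be a finite graph containing $\Gamma_0$ and $g(C')$. Put
\[
\Delta'=(\Gamma\times\{0\})\cup(\Gamma_0\times(-1,1)).
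\]

\begin{pr}\label{pr:lift}
There is a circle invariant Lagrangian fibration $f':Z'\to S^2\times(-1,1)$ with second component $\mu$, regular outside $\Delta'$. Its fibers outside $\Delta'$ miss the fixed locus. Each is of the form $L(\lambda,F)$, where $F$ has Maslov class zero and non-zero homology class, and is Hamiltonian isotopic to a torus disjoint from $C'$.
\end{pr}

\begin{proof}
Begin with $(g\circ q,\mu)$, where $q$ is given by Proposition~\ref{pr:q}. Write $F_b=g^{-1}(b)$. For $\lambda\neq0$, the fiber over $(b,\lambda)$ is a circle bundle over $q_\lambda^{-1}(F_b)$. For $\lambda=0$, it is the closure of a circle bundle over $q_0^{-1}(F_b\setminus C')$, obtained by adding $F_b\cap C'$. These are singular Lagrangians. By Propositions~\ref{pr:q} and~\ref{pr:k3}, this map has all the required properties except smoothness over $(S^2\setminus\Gamma)\times\{0\}$.

Near that set, use $(q^+,\mu)$ as a smooth chart on $Z'/S^1$. Identify a neighborhood of $F_b$ with a neighborhood of the zero section of $T^*F_b$, smoothly in $b$. By Proposition~\ref{pr:q}\ref{it:qpm}, the fiber over $(b,\lambda)$ corresponds to the graph of a closed $1$-form $\alpha_{b,\lambda}$. This form vanishes for $\lambda\geq0$ and is smooth for $\lambda\leq0$. Replace it by
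\[
\chi(\lambda/\delta(b))\,\alpha_{b,\lambda},
\]
where $\chi$ vanishes near $0$ and equals $1$ on $(-\infty,-1]$, and $\delta$ is a positive function on $S^2\setminus\Gamma$. The new forms are closed and smooth in $(b,\lambda)$.

We have $\alpha_{b,\lambda}=O(\lambda)$, together with its derivatives along $F_b$ and in $b$. So, at each level $\lambda$, the change is $O(\delta+|d\delta|)$ in $C^1$, locally uniformly in $b$. Choose $\delta$ sufficiently small in the strong $C^1$ topology. Then the new tori foliate the same set as the old ones, and the modified tori stay away from $\pi^{-1}(C')$. The modification extends continuously by the identity over $\Gamma\times(-1,1)$. This defines $f'$.
\end{proof}

\subsection{Transport}
We return to the datum $(S,\cO(1),\sigma)$ of Section~\ref{ssec:degdef}.

\begin{lm}\label{lm:path}
There is a smooth path of conic data $(S_s,\cL_s,\sigma_s)$, $s\in[0,1]$, from $(S',\cL',\sigma')$ to $(S,\cO(1),\sigma)$ with the following properties.
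\begin{enumerate}
\item The curve $C_s$ is smooth for $s>0$. For small $s$, the datum is $(S',\cL',\sigma'+s\sigma'')$, where $\sigma''$ is non-zero at the nodes of $C'$.
\item\label{it:class} The fiber class of $g$ is transported to a class $e$ on $S$ with $e\cdot H_2\neq0$.
\end{enumerate}
\end{lm}

\begin{proof}
We use the following facts from~\cite[Chapters 6 and 14]{Hu}. Primitive vectors of square $32$ in the K3 lattice are all equivalent, and the complement $\ell^\perp$ of such a vector has a hyperbolic plane as an orthogonal summand. Marked K3 surfaces on which $\ell$ is ample have a fine moduli space, the complement of the root hyperplanes in the period domain of $\ell^\perp$. It has two components. They are exchanged by an isometry fixing $\ell$, and each is preserved by reflections in roots of $\ell^\perp$.

So, there is a path of polarized surfaces from $S'$ to $S$. It carries the fiber class to a non-zero class $e\in\ell^\perp$. Changing the path, we may replace $e$ by $e+(e\cdot R)R$ for any root $R\in\ell^\perp$. If $e\cdot H_2=0$, it therefore suffices to find a root with $(e\cdot R)(H_2\cdot R)\neq0$. Let $e_1,e_2$ be the standard basis of the hyperbolic plane. For each $n$ in its complement in $\ell^\perp$,
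\[
R_n=e_1-(1+n^2/2)e_2+n
\]
is a root. A non-zero linear form on $\ell^\perp$, evaluated on $R_n$, is a non-zero polynomial in $n$. Both $e$ and $H_2$ define non-zero linear forms, so a suitable $n$ exists. This gives~\ref{it:class}.

The linear systems $|\cL_s^2|$ have constant dimension and no base points, so their singular members have real codimension at least two. Thus, we can choose $\sigma_s$ as required. Positively curved metrics can be chosen along the path by convexity.
\end{proof}

\begin{pr}\label{pr:fibZ}
There is a Lagrangian fibration $Z\to S^2\times(-1,1)$ with second component $\mu$, regular outside $\Delta'$. Each fiber outside $\Delta'$ is Hamiltonian isotopic to an admissible torus $L(\lambda,F)$ at the same level with $F\cdot H_2\neq0$.
\end{pr}

\begin{proof}
Let $Z_s$ be the conic bundles along the path of Lemma~\ref{lm:path}. Extend the forms $\omega_{S_s}$ to a closed form on the total space of the surfaces, and extend $d^c\log N$ to an invariant $1$-form. This gives a closed invariant $2$-form on the total space of the $Z_s$ with moment map $\mu$. Its parallel transport is equivariant and preserves $\mu$. Since $\mu$ is proper, parallel transport exists for all $s>0$.

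For small $s$, use the complex manifold $\{uv=\sigma'+s\sigma''\}$ with its natural K\"ahler form. The function $s$ has non-degenerate critical points at the double points of $Z'$. Altogether, we obtain a continuous equivariant map $Z\to Z'$ that preserves $\mu$, collapses a Lagrangian sphere to each double point, and is a symplectomorphism elsewhere. Compose it with $f'$.

A fiber outside $\Delta'$ is invariant and misses the fixed locus, so it is a torus $L(\lambda,F)$. Suppose $\lambda\neq0$. Parallel transport identifies the reduced spaces at level $\lambda$ for all $s\in[0,1]$. So, $F$ has Maslov class zero and homology class $e$. Under this identification, the curves $C_s$ form a symplectic isotopy for $s>0$ and converge to $C'$ as $s\to0$. By Proposition~\ref{pr:lift}, $F$ is Hamiltonian isotopic to a torus that misses $C_s$ for small $s$. By Lemma~\ref{lm:iso}, it is Hamiltonian isotopic to one that misses $C_1=C$.

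Suppose $\lambda=0$. Then $F$ misses $C$ because the fiber misses the fixed locus. Its Maslov and homology classes are those of nearby fibers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
By Moser's theorem, we may take $X=X_{\e_0}$. Regard $S^3$ as $S^2\times(-1,1)$ with two poles added. Define $f$ on $\iota_{\e_0}(Z)$ by Proposition~\ref{pr:fibZ}, and send $K_\pm$ to the poles. By Proposition~\ref{pr:emb}, $f$ is a Lagrangian fibration. It is regular outside the finite graph $\Delta$ obtained by adding the poles to $\Delta'$. Apply Theorem~\ref{tm:obs}.
\end{proof}

\section{Special Lagrangian tori}\label{sec:slag}
In this section, $\omega_S$ denotes the Ricci-flat form on $S$ in the class $\ell$. We lift a special Lagrangian fibration of $S$ to the neck of $X_\e$, and then compare the lifted tori with those of Theorem~\ref{tm:obs}.

\subsection{Tori in the K3 surface}
\begin{lm}\label{lm:hk}
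After a small perturbation of $u$, the surface $S$ has a special Lagrangian torus fibration $g:S\to S^2$, with finitely many singular fibers, whose fiber class pairs non-trivially with $H_2$.
\end{lm}

\begin{proof}
Let $e$ be the class of Lemma~\ref{lm:path}. It satisfies $e^2=e\cdot\ell=0$ and $e\cdot H_2\neq0$, so $\Omega_S(e)\neq0$ by the Hodge index theorem. Vary $S$ among the hyperplane sections of $Y_+$. The real vanishing cohomology is irreducible under monodromy~\cite[Section 3.2]{Vo}, and it is not entirely of type $(1,1)$. So, the real classes that remain of type $(1,1)$ are spanned by $H_1,H_2$. Hence, for an integral class $\alpha$ outside the span of $e,H_1,H_2$, the holomorphic function $\Omega_S(\alpha)/\Omega_S(e)$ is not a real constant. Choose $u$ so that none of these countably many functions takes a real value.

Normalize $\Omega_S(e)$ to be real. Hyperk\"ahler rotation gives a complex structure whose curves are special Lagrangian and whose $(1,1)$ classes are those orthogonal to $\omega_S$ and $\operatorname{Im}\Omega_S$. Its N\'eron--Severi group is rationally spanned by $e$ and $D=3H_1-2H_2$. We have $D^2<0$ and $e\cdot D=-8\,e\cdot H_2\neq0$, so this lattice is hyperbolic. Since it represents zero, the rotated surface has an elliptic fibration~\cite[Chapter 11]{Hu}. The complement of $D$ in the lattice is positive definite. So, the fiber class pairs non-trivially with $D$, and hence with $H_2$.
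\end{proof}

\subsection{Tori in the neck}
By~\cite{CGZ}, there is a function $\varphi$ on $\Proj^{17}$ such that $dd^c\log(e^\varphi|z|^2)$ is K\"ahler and restricts to $\omega_S$. View $X_\e$ as the hypersurface~\eqref{eq:hyp}, and on $M$ put
\[
\|u\|^2=\frac{|u|^2}{|u|^2+|v|^2+e^\varphi|z|^2},\qquad\Lambda=|\log\e^2|,\qquad y=-\frac{\log\|u\|^2}{\Lambda}.
\]
Let $\omega_{CY}$ be the Ricci-flat form on $X_\e$ in the class $\ell$. The following is the case $n=3$, $m=1$, $d_0=d_1=1$ of~\cite[Theorem 1.1]{LT}. In this case, the real Monge--Amp\`ere equation there is an ordinary differential equation, whose solution gives the form below.

\begin{tm}[Li--Tosatti]\label{tm:LT}
Let $\omega_A=\frac34\Lambda\,dd^c(y^{4/3})$. For each $c>0$, the norm $|\omega_{CY}-\omega_A|_{\omega_A}$ tends to zero uniformly on $X_\e\cap\{c\leq y\leq1-c\}$ as $\e\to0$. The same holds with $u$ and $v$ exchanged.
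\end{tm}

Choose a smooth retraction of a neighborhood of $S\subset M$ onto $S$, covered by a unitary map of line bundles that is the identity over $S$. The section $u$ then identifies the region $c\leq y\leq1-c$ of $X_\e$ with the corresponding region in the total space of $\cL=\cO(1)|_S$. In the cylindrical metric, the complex structures agree up to errors $O(\e^c)$ in every $C^k$. So do the holomorphic volume form $\Omega$ and $\frac{du}{u}\wedge\Omega_S$.

Let $K\subset S^2$ be a closed disk containing no singular value of $g$. Since the fibers are Lagrangian, $\cL$ has a unitary trivialization near $g^{-1}(K)$, with angle coordinate $\vartheta$. A \textbf{model torus} is the part of a level set of $y$ that lies over a fiber of $g$.

\begin{pr}\label{pr:neck}
For $\e$ small, there is an embedding into $X_\e$ of the region $2c\leq y\leq1-2c$ over $g^{-1}(K)$ that takes each model torus to a special Lagrangian torus. Its $C^1$ distance from the inclusion, in the Ricci-flat metric, tends to zero with $\e$.
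\end{pr}

\begin{proof}
We unwrap the collapsing circle, as in~\cite{Zh}. Let $d=\lfloor\sqrt\Lambda\rfloor$, and pass to the $d$-fold cyclic cover with coordinates $\vartheta'=\vartheta/d\in\R/2\pi\Z$ and $t=\Lambda y/d$. In the fixed product metric on $S\times\R\times S^1$, uniformly in every $C^k$,
\[
\omega_A=y^{1/3}\omega_S+\frac{y^{-2/3}}{6\pi}\,d\vartheta'\wedge dt+o(1),\qquad d^{-1}\Omega=(i\,d\vartheta'-\tfrac12dt)\wedge\Omega_S+o(1),
\]
and all derivatives of $y$ are $o(1)$. The form $\omega_{CY}$ is bounded in every $C^k$ in these coordinates~\cite[Remark 1.2]{LT}. By interpolation, it has the same expansion as $\omega_A$. Thus, near each model torus, $(\omega_{CY},d^{-1}\Omega)$ is $o(1)$-close to the product Calabi--Yau structure obtained by freezing $y$. The model torus is special Lagrangian for this product structure. Up to translation in $t$, these models form a compact family.

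The restriction of $\omega_{CY}$ to a model torus is exact, because $\cL$ is trivial on it. Choose the phase of $\Omega$ so that the restriction of $\operatorname{Im}\Omega$ is also exact. Identify normal fields with $1$-forms using the product structure. The special Lagrangian equation is then a map from $1$-forms orthogonal to the harmonic forms to pairs consisting of an exact $2$-form and an exact $3$-form. For the product structure, its linearization is $\alpha\mapsto(d\alpha,d{*\alpha})$ up to non-zero constants, which is invertible in H\"older spaces~\cite{Mc}.

The implicit function theorem gives a unique small solution for each model torus. The solution and its derivatives in the parameters of the torus are $o(1)$, since this holds for the error term. Together, the solutions define a map $C^1$-close to the inclusion, hence an embedding. By uniqueness, it commutes with the deck transformations and descends.
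\end{proof}

\subsection{Comparison}
\begin{lm}\label{lm:compare}
Suppose $c<1/4$. For $\e$ small, the tori of Proposition~\ref{pr:neck} are deformation equivalent to a torus satisfying the hypotheses of Theorem~\ref{tm:obs}.
\end{lm}

\begin{proof}
For $s\in[0,1]$, consider the cohomologous K\"ahler forms
\[
\omega^s=dd^c\log(|u|^2+|v|^2+e^{s\varphi}|z|^2)
\]
on $X_\e\subset\Proj^{19}$. In the chart $u=1$, write $z=rz'$ and $\e=r\delta$. Then $X_\e$ and $r^{-2}\omega^s$ become
\[
\{z'\,|\,(\delta,\delta r^2\sigma(z'),z')\in\widehat M\},\qquad dd^c\big(r^{-2}\log(1+r^2e^{s\varphi}|z'|^2+r^4|\sigma(z')|^2)\big).
\]
For $z'$ in a compact set away from the origin, both depend smoothly on $(s,r,\delta)$, including at $r=0$ and at $\delta=0$.

At $r=\delta=0$, we obtain the cone over $S$ with potential $e^{s\varphi}|z'|^2$. Let $F_1$ be a fiber of $g$ over the interior of $K$. Moser's theorem gives tori $F_s\subset S$ that are Lagrangian for $dd^c\log(e^{s\varphi}|z|^2)$. The unit circle bundles $L_{s,0,0}$ over $F_s$ are Lagrangian in the cone. Apply Moser's argument first equivariantly in $r$ and then in $\delta$. We obtain a smooth family of Lagrangian tori $L_{s,r,\delta}$ for $r\leq r_0$ and $\delta\leq\delta_0$. For $r,\delta>0$, they lie in $(X_{r\delta},\omega^s)$ and are all deformation equivalent.

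If $r_0$ is small, $L=L_{0,r_0,0}\subset Z$ is an invariant torus at a level $\lambda>1/2$. It is admissible, and its image in $S$ is homologous to $F_1$. As $\delta\to0$, both $L_{0,r_0,\delta}$ and $\iota_{r_0\delta}(L)$ converge smoothly to $L$. So, they are Lagrangian isotopic for small $\delta$.

Now take $s=1$ and $r=\delta=\sqrt\e$. The torus $L'=L_{1,r,\delta}$ is $O(\sqrt\e)$-close, in every $C^k$ for the cylindrical metric, to the model torus over $F_1$ with $y=1/2$. Passing to the Ricci-flat metric costs only powers of $\Lambda$. So, there is a diffeomorphism $\psi$ of $X_\e$, isotopic to the identity and $C^1$-close to it in the Ricci-flat metric, that takes $L'$ to one of the special Lagrangian tori. The forms $\psi^*\omega_{CY}$ and $\omega^1$ are cohomologous, tame the complex structure, and vanish on $L'$. Their convex combinations complete the deformation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:slag}]
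The integral of $\omega_{CY}^3$ over the region fibered by Proposition~\ref{pr:neck} tends to
\[
(1-4c)\int_{g^{-1}(K)}\omega_S^2 .
\]
This is arbitrarily close to $32$ for suitable $c$ and $K$. Exchanging $u$ and $v$ gives a second, disjoint region. Since $\int_{X_\e}\ell^3=64$, the two regions fill the required fraction of the volume. Combine Lemma~\ref{lm:compare}, Theorem~\ref{tm:obs} and Lemma~\ref{lm:ae} for each region and each of the eight spin structures.
\end{proof}

\appendix
\section{Generic tori in a K3 surface}\label{sec:generic}
\begin{lm}\label{lm:generic}
Let $S$ be a K\"ahler K3 surface in which every curve has area greater than $a$, and let $F\subset S$ be a Lagrangian torus of Maslov class zero. There are arbitrarily small Hamiltonian perturbations of $F$ that bound no non-constant holomorphic disk of area at most $a$.
\end{lm}

\begin{proof}
Call a disk $w$ boundary injective if there is $\tau\in\partial D^2$ with $dw(\tau)\neq0$ and $w^{-1}(w(\tau))\cap\partial D^2=\{\tau\}$. By Oh's theorem~\cite{Oh}, after a generic Hamiltonian perturbation of $F$, every boundary injective holomorphic disk is regular. Here the linearized operator has index $2$, while its kernel contains the three-dimensional space of reparametrizations. So, there are no boundary injective disks.

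Suppose there is a non-constant disk $w$ of area at most $a$. By Lazzarini's theorem~\cite{La}, its class is a positive integer combination of classes of simple disks, that is, disks whose injective points are dense. So, we may assume $w$ is simple. At almost every point of $w(\partial D^2)$ with respect to length, all boundary preimages are immersion points and give the same tangent line. There are at least two of them.

Suppose that two preimages give the same direction on a set of positive length. Then there are disjoint half-disks in $D^2$ whose images are graphs of holomorphic functions over overlapping plane domains. The overlap is locally a Lipschitz domain, and the functions agree on a subset of its boundary of positive length. By the Riesz--Privalov uniqueness theorem, they agree on an open set. This contradicts simplicity.

Hence almost every point has exactly two boundary preimages, with opposite directions. Thus $w_*[\partial D^2]=0$, and $w_*[D^2]$ is a closed positive integral current. By King's theorem~\cite{Ki}, it is a positive combination of curves. So, its area exceeds $a$, a contradiction.
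\end{proof}

\section{Skeleta}\label{sec:skel}
\begin{lm}\label{lm:skel}
Let $W$ be a Stein domain of real dimension $6$, with strictly plurisubharmonic defining function $\phi$. There is a function $h$, supported in the interior, such that the skeleton of the Liouville form $d^c\phi+dh$ is a singular Lagrangian.
\end{lm}

\begin{proof}
Perturb $\phi$ in the interior to a Morse function. By Moser's argument, this amounts to changing the Liouville form by the differential of a compactly supported function. The skeleton is now the union of the stable manifolds of finitely many critical points, and these are isotropic~\cite[Chapter 11]{CE}. It remains to place each subcritical stable manifold in the closure of a Lagrangian one.

Let $p$ be a critical point of index at most $2$, and let $\Sigma$ be a level set above all critical points. The unstable manifold of $p$ has dimension at least $4$. So, it is not contained in the skeleton, and it meets $\Sigma$ in a submanifold $U$ of dimension at least $3$. At some point $x$, the manifold $U$ is not tangent to the contact distribution. Hence there is a Legendrian plane $P\subset T_x\Sigma$ transverse to $U$.

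By~\cite[Proposition 12.21]{CE}, we can modify the Weinstein structure in a small ball just above $x$ to create critical points $p_2,p_3$ of indices $2,3$, joined by one transverse trajectory. The stable manifold of $p_3$ meets $\Sigma$ in a non-empty Legendrian near $x$. In a Darboux chart, Heisenberg translations and unitary rotations preserve the contact form and act transitively on Legendrian planes. Moving the modification by such a map, we arrange that this Legendrian passes through $x$ with tangent plane $P$.

The stable manifold of $p_3$ now has transverse intersections with the unstable manifolds of $p$ and $p_2$. By the inclination lemma, its closure contains their stable manifolds. Repeat this, at successively higher levels, for each original subcritical point. Every step changes the Liouville form by the differential of a function supported in a ball.
\end{proof}

\end{document}
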